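\documentclass[10pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\def\E{\mathsf{E}}
\def\F{{\mathbb F}}
\def\e{\mathrm{e}}

\title{The exponent $8/3$ in the energy variant of the sum-product problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite subset $A$ of any field can be split into two parts, so that the additive energy of one and the multiplicative energy of the other are $O(|A|^{8/3}\log|A|)$, provided $|A|\le p^{1/2}$ in characteristic $p$. This improves the exponent $11/4$ of Rudnev, Shkredov and Stevens and the later exponent $30/11$ of Xue, both proved in characteristic zero. In prime fields the estimate holds for $|A|\le p^{3/5}$, and for all larger sets we find the optimal bound, up to a logarithm. It follows that Solymosi's sum-product exponent $4/3$ holds in every field, for differences as well as sums. The proof applies the recent Szemer\'edi-Trotter theorem for finite fields to level sets of the Fourier transform.
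\end{abstract}

\maketitle

\section{Preface}

Balog and Wooley \cite{BW} discovered that a finite set of real numbers can always be cut into a part with small additive energy and a part with small multiplicative energy. Rudnev, Shkredov and Stevens \cite{RSS} brought the quantitative form of this statement level with the sum-product exponent $5/4$ of Elekes \cite{E}. Shakan \cite{Sh} and Xue \cite{X} moved it a little further. The next landmark, the exponent $4/3$ of Solymosi \cite{Sol}, has had no energy counterpart. Solymosi adds points lying on neighbouring lines through the origin. This needs an order on the field. It also needs these particular sums to fall into a small set, which a large additive energy does not guarantee.

In this paper we reach that landmark, in every field. We use the Szemer\'edi-Trotter theorem recently established over arbitrary fields by Lewko \cite{L} and by Miao and Xie \cite{MX}, and refined by Yu \cite{Yu}. Substituting it into the known arguments would reproduce the known real exponents. The gain comes from applying it to \emph{frequencies} rather than to elements of the set.

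In outline, we first map the set into a finite field, even if it consists of integers. Additive structure provides a majorant of the set whose Fourier transform lives, essentially, on one set $S$ of large coefficients. Parseval's identity turns the correlation of this majorant with its dilates into a count of collinear pairs in $S\times S$. The set $S$ may occupy a positive proportion of the field, but the new incidence theorem remains effective for such sets.

Several ingredients are borrowed. The use of sum-product information on a set of large Fourier coefficients goes back at least to Bourgain, Glibichuk and Konyagin \cite{BGK}. Lemma \ref{l:pairs} is a standard deduction from a Szemer\'edi-Trotter bound, cf.\ \cite{MRS}. The final decomposition, obtained by one minimisation rather than by iteration, is in the spirit of the duality arguments surveyed by Gowers \cite{Gow}.

We do not reach the conjectured exponent $7/3$. In prime fields, however, our estimate is optimal, up to a logarithm, for all sets with at least $p^{3/5}$ elements.

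\section{Introduction and main results}

Throughout, $\F$ is a field of characteristic $p$, with the convention $p=\infty$, $1/p=0$ in characteristic zero. The set $A\subset\F$ is finite, $|A|\ge 2$ and $0\notin A$. Logarithms are to base $2$. The constants implied by $\ll$, $\gg$ and $O$ are absolute, and $\lesssim$ also hides a fixed power of $\log|A|$.

The additive and multiplicative energies of $A$ are
\begin{align*}
\E^+(A)&=|\{(a,b,c,d)\in A^4:\ a+b=c+d\}|,\\
\E^\times(A)&=|\{(a,b,c,d)\in A^4:\ ab=cd\}|.
\end{align*}
By the Cauchy-Schwarz inequality,
\begin{equation}\label{CS}
\E^+(A)\ge\frac{|A|^4}{|A\pm A|},\qquad \E^\times(A)\ge\frac{|A|^4}{|A\cdot A|},\qquad \E^\times(A)\ge\frac{|A|^4}{|A/A|}.
\end{equation}

Both energies of a set can be of order $|A|^3$, so an energy form of the sum-product problem has to allow passing to a subset. Even then there is a limit. Balog and Wooley observed that for a suitable union of $n$ dilates of an interval of $n^2$ integers, every subset containing half of the elements has both energies $\gg|A|^{7/3}$. This led to the following, stated as \cite[Conjecture 2]{RSS}.

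\begin{conjecture}\label{conj}
Every $A\subset\mathbb R$ has a subset $A'$ with $|A'|\ge|A|/2$ and
$$\min[\E^+(A'),\,\E^\times(A')]\lesssim|A|^{7/3}.$$
\end{conjecture}

The main result of \cite{RSS} towards it is the next theorem.

\begin{theorem}[\cite{RSS}]\label{t:RSS}
There is a partition $A=B\sqcup C$ with
\begin{equation}\label{delta}
\max[\E^+(B),\,\E^\times(C)]\lesssim|A|^{3-\delta},
\end{equation}
where $\delta=1/4$ if $\F=\mathbb C$, and $\delta=1/5$ if $\F$ is arbitrary and $|A|\le p^{5/8}$.
\end{theorem}

Over the reals, the earlier values were $\delta=2/33$ in \cite{BW} and $\delta=1/5$ in \cite{KS}. Later Shakan \cite{Sh} obtained $\delta=7/26$ and Xue \cite{X} obtained $\delta=3/11$, which is the best value we know of in any field.

The incidence theorem behind our improvement is the following.

\begin{theorem}[\cite{L}, \cite{MX}, \cite{Yu}]\label{t:ST}
Let $q$ be a power of the prime $p$, and let $\mathcal P\subseteq\F_q^2$ have $m$ points. Let $k$ be a real number with $k\ge 4q/p$ and $k>4m/q$. Then at most
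$$\frac{64m^2}{k^3}+\frac{4m}{k}$$
of the lines $\{(\xi,\eta):\xi+\lambda\eta=\zeta\}$, $\lambda,\zeta\in\F_q$, contain $k$ or more points of $\mathcal P$.
\end{theorem}

Apart from the constants, the case $q=p$ is due to Lewko and to Miao and Xie, and the general case follows from \cite[Theorem 1.2]{Yu}. As these results are recent and we need this particular form, we include a proof in Section \ref{s:ST}.

Our main result gives $\delta=1/3$ in all fields.

\begin{theorem}\label{t:main}
Let $A\subset\F$. Suppose that $|A|\le p^{1/2}$, or that $\F=\F_p$ and $|A|\le p^{3/5}$. Then there is a partition $A=B\sqcup C$ with
$$\max[\E^+(B),\,\E^\times(C)]\ll|A|^{8/3}\log|A|.$$
In particular, some $A'\subseteq A$ with $|A'|\ge|A|/2$ satisfies
$$\min[\E^+(A'),\,\E^\times(A')]\ll|A|^{8/3}\log|A|.$$
\end{theorem}

In characteristic zero there is no restriction on $|A|$. In prime fields we can treat sets of every size.

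\begin{theorem}\label{t:prime}
Every $A\subset\F_p$ has a partition $A=B\sqcup C$ with
\begin{equation}\label{prime}
\max[\E^+(B),\,\E^\times(C)]\ll|A|^{8/3}\log|A|+\frac{|A|^{7/2}}{p^{1/2}}.
\end{equation}
Conversely, for $2\le n\le p-2$ there is a set $A\subset\F_p^*$ with $|A|=n$, all of whose subsets of size at least $n/2$ have both energies $\gg n^{7/2}p^{-1/2}$.
\end{theorem}

The converse comes from a known example, see Garaev \cite{Gar} and \cite{BW}. It shows that \eqref{prime} is optimal up to a constant for $|A|\ge p^{3/5}\log^{6/5}p$, and up to a logarithm for $|A|\ge p^{3/5}$. Thus, in the prime field case of Theorem \ref{t:main}, neither of the exponents $8/3$ and $3/5$ can be improved while the other is kept.

\begin{remark}
Conjecture \ref{conj}, which asks for $\delta=2/3$, is neither proved nor disproved here. The Erd\H os-Szemer\'edi conjecture itself is false over $\mathbb R$, by work of Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}. The real sum-product exponent lies between $1.338794$ and $1.897789$, see \cite{Real}. This is compatible with the exponent $5/3$ that Conjecture \ref{conj} would give. By \eqref{CS}, the estimate \eqref{delta} with $\delta=0.339$ would already improve the lower of these two bounds.
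\end{remark}

\subsection{Further results}
Theorems \ref{t:main} and \ref{t:prime} are special cases of a decomposition with two parameters. We state it next, together with two other consequences.

\subsubsection{Decomposition and energy inequalities}

\begin{theorem}\label{t:dec}
Let $A\subset\F$, and let $M,N>0$ satisfy
\begin{equation}\label{h1}
M^2N\ge|A|^8\log^3|A|.
\end{equation}
Suppose also that
\begin{equation}\label{h2}
M^2N\ge|A|^{10}/p,
\end{equation}
or that
\begin{equation}\label{h3}
\F=\F_p\quad\text{and}\quad MN\ge|A|^7/p.
\end{equation}
Then there is a partition $A=B\sqcup C$ with $\E^+(B)\ll M$ and $\E^\times(C)\ll N$.
\end{theorem}

For any field and any $A$ one may take $M=N=|A|^{8/3}\log|A|+|A|^{10/3}p^{-1/3}$. The last term is at most $|A|^{14/5}$ when $|A|\le p^{5/8}$, so Theorem \ref{t:dec} contains Theorem \ref{t:RSS} throughout its range.

One can also prescribe the sizes of the parts.

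\begin{corollary}\label{c:halves}
Let $A\subset\F$ and $|A|\le p^{1/2}$. There is a partition $A=B\sqcup C$ with $|B|=\lfloor|A|/2\rfloor$ and
\begin{equation}\label{halves}
\E^+(B)^2\,\E^\times(C)\ll|A|^8\log^3|A|.
\end{equation}
\end{corollary}

An arithmetic progression shows that the exponent $8$ cannot be lowered. Since $\E^+(B)\le|A|^3$, the estimate \eqref{halves} implies the ``few sums, many products'' inequality $\E^+(B)^3\,\E^\times(C)\lesssim|A|^{11}$, proved over $\mathbb C$ in \cite[Theorem 12]{RSS}.

\subsubsection{Sum-product estimates}

\begin{corollary}\label{c:sp}
Let $A\subset\F$. Let $\Sigma$ be either of $|A+A|$, $|A-A|$, and let $\Pi$ be either of $|A\cdot A|$, $|A/A|$. Then
\begin{equation}\label{sp1}
\Sigma^2\,\Pi\gg\min\left(\frac{|A|^4}{\log^3|A|},\ p|A|^2\right).
\end{equation}
If $\F=\F_p$, then also
\begin{equation}\label{sp2}
\max(\Sigma,\Pi)\gg\min\left(\frac{|A|^{4/3}}{\log|A|},\ \sqrt{p|A|}\right).
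\end{equation}
\end{corollary}

For sums of real numbers, \eqref{sp1} is Solymosi's inequality with two extra logarithms. His proof does not apply to differences, for which one may compare the exponents $1+105/347$ (products) and $1+15/49$ (ratios) of \cite{X}. In positive characteristic, Lewko \cite{L} obtained the exponents $49/38-\varepsilon$ for $|A|\le p^{1/3}$ and $52/41-\varepsilon$ for $|A|\le p^{41/71}$. The optimal bound $\sqrt{p|A|}$ was proved by Garaev \cite{Gar} for $|A|\ge p^{2/3}$. The estimate \eqref{sp2} extends it to $|A|\ge p^{3/5}\log^{6/5}p$.

\section{Proof of Theorem \ref{t:dec}}

Until the conclusion of the proof we work in a finite field $\F_q$ of characteristic $p$. Put
$$\kappa=0\quad\text{if }q=p,\qquad\qquad\kappa=1/p\quad\text{if }q>p.$$
Fix a nontrivial additive character $\e$ of $\F_q$ and write $\widehat f(\xi)=\sum_x f(x)\e(-x\xi)$. Then
$$f(x)=\frac1q\sum_\xi\widehat f(\xi)\e(x\xi),\qquad\sum_x|f(x)|^2=\frac1q\sum_\xi|\widehat f(\xi)|^2.$$

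We begin by putting Theorem \ref{t:ST} into a convenient form.

\begin{lemma}\label{l:pairs}
Let $S\subseteq\F_q$ and $Q\subseteq\F_q^*$ be nonempty, and put $\sigma=|S|/q$. Let $R(\lambda)$ be the number of solutions of
$$\xi+\lambda\eta=\xi'+\lambda\eta',\qquad\xi,\eta,\xi',\eta'\in S,\qquad(\xi,\eta)\ne(\xi',\eta').$$
Then
$$\frac1{q^3}\sum_{\lambda\in Q}R(\lambda)\ll|Q|^{1/2}\sigma^3+|Q|\sigma^4+\kappa|Q|\sigma^2.$$
\end{lemma}

\begin{proof}
Write $s=|S|$, and let $\nu(\lambda,\zeta)$ be the number of points of $S\times S$ on the line $\xi+\lambda\eta=\zeta$. Then $\nu\le s$, $\sum_\zeta\nu(\lambda,\zeta)=s^2$ and $R(\lambda)\le\sum_\zeta\nu(\lambda,\zeta)^2$. Set
$$k_0=\frac{4q}{p}+\frac{5s^2}{q}+\frac{s}{|Q|^{1/2}}.$$
The lines with $\lambda\in Q$ and $\nu<k_0$ contribute at most $k_0|Q|s^2$ to $\sum\nu^2$. For $k\ge k_0$, Theorem \ref{t:ST} shows that the lines with $k\le\nu<2k$ contribute $O(s^4/k+s^2k)$. Summing over $k=2^jk_0\le s$ gives $O(s^4/k_0+s^3)=O(|Q|^{1/2}s^3)$. Hence
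$$\sum_{\lambda\in Q}R(\lambda)\ll|Q|^{1/2}s^3+\frac{|Q|s^4}{q}+\frac{q|Q|s^2}{p},$$
which is the claim for $q>p$.

If $q=p$ and $|Q|\le s^2$, the last term is at most the first. If $|Q|>s^2$, note that two distinct points determine at most one $\lambda$, so $\sum_\lambda R(\lambda)\le s^4\le|Q|^{1/2}s^3$.
\end{proof}

The next proposition is the Fourier dual of this lemma. It takes the place of Solymosi's geometric argument.

\begin{proposition}\label{p:dil}
Let $S\subseteq\F_q$ be nonempty and put $\sigma=|S|/q$. Let $f:\F_q\to\mathbb C$ satisfy $|\widehat f|\le 1_S$. Define
$$\mu=\frac1q\sum_x|f(x)|^2,\qquad\Phi=|f|^2-\mu,\qquad\Gamma(\lambda)=\sum_{x\ne0}\Phi(x)\Phi(\lambda x).$$
Then $\mu\le\sigma/q$, and for every $Q\subseteq\F_q^*$
\begin{equation}\label{dil}
\sum_{\lambda\in Q}|\Gamma(\lambda)|\ll|Q|^{1/2}\sigma^3+\kappa|Q|\sigma^2.
\end{equation}
\end{proposition}

\begin{proof}
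Parseval's identity gives $q\mu\le\sigma$. Therefore $\sum_x|\Phi(x)|\le2\sigma$ and
$$\sum_{\lambda\ne0}|\Gamma(\lambda)|\le\Big(\sum_{x\ne0}|\Phi(x)|\Big)^2\le4\sigma^2.$$
This proves \eqref{dil} when $|Q|\ge\sigma^{-2}$.

Suppose that $|Q|<\sigma^{-2}$. For $\lambda\ne0$, Fourier inversion and orthogonality give
$$\sum_{x\in\F_q}|f(x)f(\lambda x)|^2=\frac1{q^3}\sum_{\xi+\lambda\eta=\xi'+\lambda\eta'}\widehat f(\xi)\widehat f(\eta)\overline{\widehat f(\xi')\widehat f(\eta')}.$$
The terms with $(\xi,\eta)=(\xi',\eta')$ contribute exactly $q^{-3}(q^2\mu)^2=q\mu^2$. Thus
$$\Big|\sum_{x\in\F_q}\Phi(x)\Phi(\lambda x)\Big|=\Big|\sum_{x\in\F_q}|f(x)f(\lambda x)|^2-q\mu^2\Big|\le\frac{R(\lambda)}{q^3}.$$
Both $|f(0)|^2$ and $\mu$ lie in $[0,\sigma^2]$, so $|\Phi(0)|\le\sigma^2$. It follows that $|\Gamma(\lambda)|\le q^{-3}R(\lambda)+\sigma^4$. Now apply Lemma \ref{l:pairs}, and observe that $|Q|\sigma^4\le|Q|^{1/2}\sigma^3$.
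\end{proof}

We next pass to energies, which it is convenient to define for weights. For nonnegative functions $u,v$ supported on $A\subseteq\F_q^*$, put
$$\phi(x)=\sum_{a+b-c=x}u(a)u(b)u(c),\qquad\psi(x)=\sum_{ab/c=x}v(a)v(b)v(c),$$
where $a,b,c$ range over $A$, and
$$\E^+(u)=\sum_{a\in A}u(a)\phi(a),\qquad\E^\times(v)=\sum_{a\in A}v(a)\psi(a).$$
These are weighted counts of additive and multiplicative quadruples. For indicator functions they agree with the earlier definitions. We write $\|u\|_1=\sum_a u(a)$.

\begin{proposition}\label{p:key}
With this notation,
\begin{equation}\label{key}
\sum_{x\ne0}\phi(x)^2\psi(x)\ll\E^+(u)^{3/2}\,\E^\times(v)^{3/4}\log^{3/4}|A|+\|u\|_1^2\,\E^+(u)\,\Delta.
\end{equation}
Here one may always take $\Delta=\|v\|_1(\E^\times(v)/p)^{1/2}$, and if $q=p$ one may take $\Delta=\|v\|_1^3/p$.
\end{proposition}

\begin{proof}
By homogeneity we assume that $\|u\|_1=\|v\|_1=1$. Write $n=|A|$, $\E^+=\E^+(u)$ and $\E^\times=\E^\times(v)$. By Cauchy-Schwarz, $n^{-2}\le\E^+\le1$ and $\E^\times\ge1/q$. Put
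$$\Delta_0=1/q+(\kappa\E^\times)^{1/2}.$$
Then $\Delta_0\le2(\E^\times/p)^{1/2}$, and $\Delta_0=1/p$ if $q=p$. So it suffices to prove \eqref{key} with $\Delta_0$ in place of $\Delta$.

We first show that for $f$ and $\sigma$ as in Proposition \ref{p:dil},
\begin{equation}\label{flat}
\sum_{x\ne0}|f(x)|^2\psi(x)\ll\sigma^{3/2}(\E^\times)^{3/4}\log^{1/4}n+\sigma\Delta_0.
\end{equation}
Since $\sum_x\psi(x)=1$, the left-hand side equals $\mu+\sum_{x\ne0}\Phi(x)\psi(x)$, and $\mu\le\sigma/q$. Let $\rho(y)=\sum_{b/c=y}v(b)v(c)$, so that $\sum_y\rho(y)=1$ and $\sum_y\rho(y)^2=\E^\times$. Then
$$\sum_{x\ne0}\Phi(x)\psi(x)=\sum_{y\ne0}\rho(y)\sum_{a\in A}v(a)\Phi(ay).$$
Applying Cauchy-Schwarz in $y$ and expanding the square, we get
\begin{equation}\label{sq}
\Big(\sum_{x\ne0}\Phi(x)\psi(x)\Big)^2\le\E^\times\sum_{a,a'\in A}v(a)v(a')\Gamma(a'/a)=\E^\times\sum_{\lambda\ne0}\rho(\lambda)\Gamma(\lambda).
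\end{equation}
List the support of $\rho$, which has at most $n^2$ elements, as $\lambda_1,\lambda_2,\dots$, with the values $\rho_j=\rho(\lambda_j)$ nonincreasing. Extend the sequence $\rho_j$ by zeros. Summation by parts and \eqref{dil} give
\begin{align*}
\sum_j\rho_j|\Gamma(\lambda_j)|&=\sum_j(\rho_j-\rho_{j+1})\sum_{i\le j}|\Gamma(\lambda_i)|\\
&\ll\sum_j(\rho_j-\rho_{j+1})\big(j^{1/2}\sigma^3+\kappa j\sigma^2\big)\\
&\le\sigma^3\sum_{j\le n^2}\rho_j\,j^{-1/2}+\kappa\sigma^2\;\ll\;\sigma^3(\E^\times\log n)^{1/2}+\kappa\sigma^2.
\end{align*}
The last step is Cauchy-Schwarz again. Substituting this into \eqref{sq} proves \eqref{flat}.

We now split $\phi$ into functions to which \eqref{flat} applies. We have
$$|\widehat u|\le1,\qquad|\widehat\phi|=|\widehat u|^3,\qquad\E^+=\frac1q\sum_\xi|\widehat u(\xi)|^4.$$
Let $J\ge0$ be the least integer with $2^{-4J}\le\E^+$, so that $J+1\ll\log n$. Partition $\F_q$ into the sets
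$$S_j=\{\xi:2^{-j-1}<|\widehat u(\xi)|\le2^{-j}\}\quad(0\le j<J),\qquad S_J=\{\xi:|\widehat u(\xi)|\le2^{-J}\}.$$
With $\sigma_j=|S_j|/q$,
\begin{equation}\label{levels}
\sum_{j=0}^J2^{-4j}\sigma_j\le16\,\E^++2^{-4J}\le17\,\E^+.
\end{equation}
Define $f_j$ by $\widehat{f_j}=2^{3j}\widehat\phi\,1_{S_j}$. Then $|\widehat{f_j}|\le1_{S_j}$ and $\phi=\sum_j2^{-3j}f_j$. The triangle inequality for the $\ell^2$ norm with weight $\psi$, together with \eqref{flat}, yields
$$\Big(\sum_{x\ne0}\phi(x)^2\psi(x)\Big)^{1/2}\ll(\E^\times)^{3/8}\log^{1/8}n\sum_{j=0}^J(2^{-4j}\sigma_j)^{3/4}+\Delta_0^{1/2}\sum_{j=0}^J2^{-j}(2^{-4j}\sigma_j)^{1/2}.$$
By \eqref{levels} and H\"older's inequality, the first sum on the right is $O((\E^+)^{3/4}\log^{1/4}n)$. The second is $O((\E^+)^{1/2})$. Squaring gives \eqref{key}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{t:dec}}
Write $n=|A|$. We first reduce to a finite field, by a standard specialisation (cf.\ \cite{VWW}). If $\F$ is finite there is nothing to do. Otherwise \eqref{h2} holds. Let $\mathcal R$ be the subring of $\F$ generated by $A$, the inverses of the elements of $A$, and the inverses of the nonzero elements of $A-A$. In characteristic zero, adjoin also the inverse of $(n^2)!$.

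The quotient of $\mathcal R$ by a maximal ideal is a field which is finitely generated as a ring, and hence is finite. Its characteristic is $p$ if $p<\infty$, and exceeds $n^2$ otherwise. In the latter case \eqref{h2} for the new field follows from \eqref{h1}. The quotient map is injective on $A$, sends no element of $A$ to zero, and decreases neither energy of any subset of $A$. A partition of the image therefore pulls back to a partition of $A$ with the same bounds. So we may assume that $\F=\F_q$.

Among all functions $u:A\to[0,1]$, with $v=1_A-u$, choose one that minimises
$$T=\frac{\E^+(u)}{M}+\frac{\E^\times(v)}{N}.$$
The minimum exists by compactness and is positive. The derivative of $T$ with respect to $u(a)$ is
$$4\left(\frac{\phi(a)}{M}-\frac{\psi(a)}{N}\right).$$
At the minimum, this derivative is nonpositive if $u(a)>0$ and nonnegative if $v(a)>0$. Put
$$\theta(a)=\min\left(\frac{\phi(a)}{M},\frac{\psi(a)}{N}\right).$$
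Then $\phi(a)/M=\theta(a)$ whenever $u(a)>0$, and $\psi(a)/N=\theta(a)$ whenever $v(a)>0$. Consequently
$$T=\sum_{a\in A}\left(u(a)\frac{\phi(a)}{M}+v(a)\frac{\psi(a)}{N}\right)=\sum_{a\in A}\theta(a).$$
By H\"older's inequality,
$$T^3\le n^2\sum_{a\in A}\theta(a)^3\le\frac{n^2}{M^2N}\sum_{x\ne0}\phi(x)^2\psi(x).$$
Apply Proposition \ref{p:key}, using $\E^+(u)\le TM$, $\E^\times(v)\le TN$ and $\|u\|_1,\|v\|_1\le n$. The first choice of $\Delta$ gives
$$T^3\ll T^{9/4}\left(\frac{n^8\log^3n}{M^2N}\right)^{1/4}+T^{3/2}\left(\frac{n^{10}}{pM^2N}\right)^{1/2}.$$
If $q=p$, the second choice gives
$$T^3\ll T^{9/4}\left(\frac{n^8\log^3n}{M^2N}\right)^{1/4}+T\,\frac{n^7}{pMN}.$$
Under either set of hypotheses we obtain $T^3\ll T^{9/4}+T^{3/2}+T$, and so $T\ll1$.

Finally, let $B=\{a\in A:u(a)\ge1/2\}$ and $C=A\setminus B$. Then $1_B\le2u$ and $1_C\le2v$, whence
$$\E^+(B)\le16\,TM\ll M,\qquad\E^\times(C)\le16\,TN\ll N.$$
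This proves Theorem \ref{t:dec}. \qed

\section{Proofs of Theorems \ref{t:main}, \ref{t:prime} and Corollaries \ref{c:halves}, \ref{c:sp}}

In this section $n=|A|$, and $c>0$ is a sufficiently small absolute constant.

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Theorem \ref{t:dec} with $M=N=n^{8/3}\log n$. Condition \eqref{h2} holds if $n\le p^{1/2}$, and \eqref{h3} holds if $\F=\F_p$ and $n\le p^{3/5}$. For $A'$ take the larger of $B$ and $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:prime}]
The estimate \eqref{prime} is Theorem \ref{t:dec} with
$$M=N=n^{8/3}\log n+n^{7/2}p^{-1/2}.$$
For the converse we recall the example from \cite{Gar}. Let $m=\lceil\sqrt{pn}\,\rceil$, which is at most $p-1$. Let $g$ be a primitive root, and put $G=\{g,g^2,\dots,g^m\}$ and $I=\{1,\dots,m\}$. The mean of $|G\cap(h+I)|$ over $h\in\F_p$ is $m^2/p\ge n$. Hence one of these intersections contains a set $A$ of $n$ elements. Every subset of $A$ has fewer than $2m$ sums and fewer than $2m$ products, and the claim follows from \eqref{CS}.
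\end{proof}

\begin{proof}[Proof of Corollary \ref{c:halves}]
Let $k=\lfloor n/2\rfloor$. Let $B_0$ have the least additive energy, say $\E_0$, among the $k$-element subsets of $A$. Apply Theorem \ref{t:dec} with $M=c\E_0$ and $N=M^{-2}n^8\log^3n$; condition \eqref{h2} holds since $n^2\le p$. We obtain $A=B_1\sqcup C_1$ with
$$\E^+(B_1)<\E_0,\qquad\E^\times(C_1)\ll\E_0^{-2}n^8\log^3n.$$
By the choice of $B_0$ we have $|B_1|<k$. Add elements of $B_0$ to $B_1$ to form a set $B$ of size $k$. The fourth root of the additive energy is subadditive on unions, being an $L^4$ norm of the Fourier transform, so $\E^+(B)\le16\,\E_0$. Since $C=A\setminus B$ is contained in $C_1$, \eqref{halves} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sp}]
Put $M=cn^4/\Sigma$ and $N=cn^4/\Pi$. By \eqref{CS}, every partition $A=B\sqcup C$ has $\E^+(B)\ge n^4/(16\Sigma)$ or $\E^\times(C)\ge n^4/(16\Pi)$. For small $c$ this contradicts the conclusion of Theorem \ref{t:dec}. So \eqref{h1} or \eqref{h2} fails, which gives \eqref{sp1}. If $\F=\F_p$, then also \eqref{h1} or \eqref{h3} fails. That is, $\Sigma^2\Pi\gg n^4/\log^3n$ or $\Sigma\Pi\gg pn$, which gives \eqref{sp2}.
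\end{proof}

\section{Proof of Theorem \ref{t:ST}}\label{s:ST}

The argument is that of Lewko \cite{L}, with Hasse derivatives in place of the first derivative, as in Yu \cite{Yu}. We claim no novelty for it. Call $(\lambda,\zeta)\in\F_q^2$ \emph{rich} if the line $\xi+\lambda\eta=\zeta$ contains at least $k$ points of $\mathcal P$. Put
$$d=\lfloor4m/k\rfloor<q,\qquad h=\lfloor k/2\rfloor.$$

The polynomials $F\in\F_q[x,y,z]$ of total degree at most $d$ in $x,y$ and degree at most $h$ in $z$ form a space of dimension $(h+1)(d+1)(d+2)/2>m(d+1)$. Hence there is such an $F\ne0$ satisfying the polynomial identities
\begin{equation}\label{van}
F(x,\xi+\eta x,\eta)=0\qquad\text{for all }(\xi,\eta)\in\mathcal P.
\end{equation}
Removing repeated factors preserves \eqref{van} and the degree bounds, so we take $F$ squarefree.

Let $(\lambda,\zeta)$ be rich. The coefficient of $t^j$ in $F(\lambda+t,\zeta+tz,z)$ is a polynomial in $z$ of degree at most $h+j$. By \eqref{van}, it vanishes at the second coordinate $\eta$ of each point of $\mathcal P$ on the line $\xi+\lambda\eta=\zeta$. These coordinates are distinct, so the coefficient is zero for $j<k/2$.

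Now let $K=\F_q(z)$ and $G(X,Y)=F(X,Y+zX,z)\in K[X,Y]$. This polynomial has degree at most $d$, and it is squarefree by Gauss's lemma. To a rich pair attach $y_0=\zeta-z\lambda\in K$; different pairs give different $y_0$. We have just shown that $(X-\lambda)^{\lceil k/2\rceil}$ divides $G(X,y_0)$. Write $G=G_0(Y)G_1(X,Y)$, where every irreducible factor of $G_1$ involves $X$. At most $d$ rich pairs have $G_0(y_0)=0$. For each of the others,
\begin{equation}\label{div}
(X-\lambda)^{\lceil k/2\rceil}\ \text{ divides }\ G_1(X,y_0).
\end{equation}
Let $w$ be the number of these other pairs. If $G_1$ is constant then $w=0$, so suppose that it is not.

Define the Hasse derivatives $G_1^{(j)}$ by $G_1(X+t,Y)=\sum_jG_1^{(j)}(X,Y)\,t^j$. Let $g$ be an irreducible factor of $G_1$, and let $r$ be the largest power of $p$ (possibly $1$) such that $g$ is a polynomial in $X^r$ and $Y$. Since $r\le d<q$, we have $r\le q/p$. Moreover,
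$$g(X+t,Y)\equiv g(X,Y)+g^*(X,Y)\,t^r\pmod{t^{r+1}},$$
where $g^*$ is nonzero, by the maximality of $r$, and has smaller degree in $X$ than $g$. Hence $G_1^{(r)}\equiv g^*\cdot(G_1/g)\pmod g$. As $G_1$ is squarefree, $g$ does not divide $G_1^{(r)}$.

The field $K$ is infinite, so a vector space over it is not a finite union of proper subspaces. Thus some $K$-linear combination $H$ of the $G_1^{(j)}$, $1\le j\le q/p$, is coprime to $G_1$. Put $\ell=\lceil k/2\rceil-q/p\ge k/4$. By \eqref{div}, for each of the $w$ pairs both $G_1$ and $H$ lie in the ideal $((X-\lambda)^\ell,\,Y-y_0)$. These ideals have codimension $\ell$ and are pairwise comaximal. The Chinese remainder theorem and B\'ezout's theorem now give
$$w\ell\le\dim_KK[X,Y]/(G_1,H)\le d^2.$$
The number of rich pairs is therefore at most $d+4d^2/k\le4m/k+64m^2/k^3$. \qed

\end{document}
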